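\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Multiphase MCF beyond neighbor switching and grain vanishing]
{Weak-strong uniqueness for planar multiphase mean curvature flow beyond neighbor switching and grain vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of planar multiphase mean curvature flow remain unique through the basic topology changes of grain growth. Consider a network flow in which edges collapse at nonzero speed and grains vanish leaving at most three arcs. Every Brakke flow with continuously moving phases that has the same initial data and satisfies the angle condition of Kim and Tonegawa coincides with it, and such flows with nearby initial data stay close to it. Brakke flows of this kind exist for all time. If no edge collapses, the angle condition is not needed, and the result covers all varifold-BV solutions. The main step is to show that the quadruple junction created by a collapsing edge must split immediately, although its tangent cone is stationary and compatible with the angle condition.
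\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Mullins's model of grain growth \cite{Mullins}, the boundaries between the grains of a planar polycrystal move by their curvature and meet in threes at angles of $120^\circ$. The network coarsens through topology changes. The two basic ones are \emph{neighbor switching} (T1), in which an edge collapses and a new edge opens across it, and the \emph{vanishing of a grain} (T2, in the case of a triangle). Classical solutions exist up to the first such event \cite{BR,GMP,MNPS} and can be restarted from irregular networks \cite{INS,LMPS}, but a restart prescribes how the singularity is resolved. Weak solutions make no such prescription. Kim and Tonegawa \cite{KT17} constructed global Brakke flows \cite{Brakke} with continuously moving phases, and Stuvard and Tonegawa \cite{ST} refined the construction to obtain varifold-BV solutions. One would like to know whether these solutions are determined by their initial data, and whether they perform the expected topology changes.

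Fischer, Hensel, Laux and Simon \cite{FHLS} proved weak-strong uniqueness up to the first topology change. Fischer, Hensel, Marveggio and Moser \cite{FHMM} went beyond one topology change, the disappearance of a closed curve in a round point, and obtained a quantitative stability estimate. To our knowledge, no uniqueness result for weak solutions reaches past a topology change that involves a triple junction. There are two obstacles. First, the network left behind is irregular. The flow emerging from it can have curvature of order $t^{-1/2}$, which leads to a non-integrable Gronwall constant. Second, a collapsing edge leaves a cross with angles of $60^\circ$ and $120^\circ$. This cross is stationary, and a BV solution is free to keep it, so some selection principle is needed. Kim and Tonegawa \cite{KT20} showed that, at almost every time, their solutions have only angles that are multiples of $60^\circ$. The cross in question satisfies this condition, however, and they left open whether such junctions can persist.

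In this paper we show that the angle condition does select the physical continuation. If an edge collapses at nonzero speed, every weak solution satisfying the condition switches neighbors at once, and it does so in a unique way. We also prove uniqueness, without any angle condition, past every singularity that leaves at most three arcs with distinct tangents. Together these results give weak-strong uniqueness and stability through any locally finite sequence of such events, in a class of solutions for which global existence is known.

Several ingredients are adapted from earlier work. The forward monotonicity formula goes back to Ilmanen \cite{Ilm95}, and renormalized versions appear in \cite{BW,DS}. Expanding networks were studied in \cite{SS,MS}. They are geodesic networks of a negatively curved metric, which Ilmanen, Neves and Schulze \cite[Theorem~4.4]{INS} used to prove that regular expanders are unique in their topological class. Linearizing a Brakke flow by means of an $L^2$ curvature bound is the method of Tonegawa and Wickramasekera \cite{TW}. We use their regularity theorem for triple junctions; as they point out, its direct analogue for quadruple junctions is false. Finally, the area function in Section~\ref{sec:close} is a version of the primitive of the Liouville form used in \cite{Neves,INS}.

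\section{Main result}

The solution concepts are given in Definitions~\ref{def:weak}--\ref{def:strong} below. In brief, a multiphase Brakke flow is an integral Brakke flow $\mu$ that carries the interfaces of a continuously moving partition $\chi$. A strong solution with standard topology changes is a piecewise smooth network flow such that, at each singular point, either at most three arcs remain or a single edge collapses at nonzero speed.

\begin{theorem}[Weak-strong uniqueness and stability]\label{thm:main}
Let $(\Gamma_t,\bar\chi(t))_{0\le t<T_*}$ be a strong solution with standard topology changes.
\begin{itemize}[leftmargin=0.8cm]
\item[i)] Let $(\mu,\chi)$ be a multiphase Brakke flow on $[0,T_*)$ that satisfies the angle condition, with $\mu_0=\Hm\llcorner\Gamma_0$ and $\chi(0)=\bar\chi(0)$. Then
\[
\mu_t=\Hm\llcorner\Gamma_t\quad\text{and}\quad\chi(t)=\bar\chi(t)\qquad\text{for all }t\in[0,T_*).
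\]
\item[ii)] Let $(\mu^n,\chi^n)$ be multiphase Brakke flows on $[0,T_*)$ that satisfy the angle condition, with
\[
\mu_0^n\rightharpoonup\Hm\llcorner\Gamma_0,\qquad \mu^n_0(\R^2)\to\Hm(\Gamma_0),\qquad \chi^n(0)\to\bar\chi(0)\text{ in }L^1_\loc.
\]
Then $\mu^n_t\rightharpoonup\Hm\llcorner\Gamma_t$ for every $t$, and $\chi^n(t)\to\bar\chi(t)$ in $L^1_\loc$, locally uniformly in $t$. On each compact interval without singular times, $\mu^n$ is for large $n$ a smooth flow of regular networks, and it converges smoothly to $\Gamma_t$.
\item[iii)] If the strong solution has no edge collapse, then \emph{i)} and \emph{ii)} hold without the angle condition. In particular, they then hold for all varifold-BV solutions.
\end{itemize}
\end{theorem}

The existence of the strong solution after a standard topology change need not be assumed.

\begin{theorem}[Continuation]\label{thm:cont}
A strong solution with standard topology changes on $[0,T]$ extends to a strong solution on $[0,T+\delta)$ for some $\delta>0$. After an edge collapse at time $T$, the quadruple junction splits into two triple junctions at distance of order $\sqrt{t-T}$. The new edge separates the two phases that did not border the collapsed edge.
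\end{theorem}

Thus the Kim--Tonegawa solution starting from a regular network is unique, and classical outside a discrete set of times, until a non-standard singularity occurs or singular times accumulate. We add four comments.

\begin{itemize}[leftmargin=0.7cm]
\item Suppose that the tangent flows at a singular point are regular shrinkers of multiplicity one with at most three half-lines. Examples are the circle, the lens and the three-ray star \cite{CG,MNPS}, which model the vanishing of a grain with zero, two or three sides. Pseudolocality \cite{INS} along the half-lines shows that the point either disappears or becomes a vertex of type (V) below. We need no convergence rate and no uniqueness of the tangent flow.
\item At an edge collapse we assume bounded curvature. This was proved in \cite{MNP} under the hypothesis that blow-up limits have multiplicity one.
\item The hypotheses cannot simply be dropped. Without the angle condition, the four arcs at an edge collapse may continue as two crossing curves; see the introduction of \cite{MNPS}. The straight $60^\circ$ cross satisfies the angle condition and can either stay or split, so the way the cross was formed has to enter. A right-angled cross can split in two ways.
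\item In contrast to \cite{FHMM}, our stability statement has no rate. We also do not prove that generic initial data lead only to standard topology changes.
\end{itemize}

\begin{definition}[Multiphase Brakke flow]\label{def:weak}
A \emph{multiphase Brakke flow} on $[0,T)$ consists of Radon measures $\mu_t$ on $\R^2$ and partitions $\chi(t)=(\chi_1,\dots,\chi_P)(t)$ of $\R^2$ with the following properties.
\begin{itemize}[leftmargin=0.8cm]
\item[a)] $\mu$ is an integral Brakke flow. That is, the masses are locally bounded, for a.e.\ $t$ the measure $\mu_t$ is the weight of an integral $1$-varifold with generalized curvature $H\in L^2_\loc(\mu_t)$, and for all $t_1<t_2$ and $0\le\phi\in C^1_c(\R^2\times[0,T))$,
\begin{equation}\label{eq:brakke}
\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(-\phi|H|^2+\nabla\phi\cdot H+\partial_t\phi\big)\,d\mu_t\,dt.
\end{equation}
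\item[b)] $|\nabla\chi_i(t)|\le\mu_t$ for all $i$ and $t$, and $t\mapsto\chi(t)$ is continuous in $L^1_\loc$.
\end{itemize}
\end{definition}

Varifold-BV solutions in the sense of \cite{FHLS,FHMM} belong to this class. Their transport equation gives the continuity of $\chi$, and the perimeter bound extends from almost all times to all times by lower semicontinuity and \eqref{eq:brakke}.

\begin{definition}[Angle condition]\label{def:angle}
The flow satisfies the \emph{angle condition} if the following holds for a.e.\ $t$. Near every point of $\supp\mu_t$, the measure $\mu_t$ is the sum of the length measures of finitely many $W^{2,2}$ arcs starting at that point, and the angles between these arcs at that point are integer multiples of $\pi/3$. The arcs may overlap.
\end{definition}

By \cite[Theorems~2.1 and~2.2]{KT20}, every partition of the plane by a closed rectifiable set of finite length is the initial datum of a multiphase Brakke flow on $[0,\infty)$ that satisfies the angle condition.

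\begin{definition}[Strong solution]\label{def:strong}
A \emph{network} is a compact set $\Gamma$ together with a partition $\bar\chi$, such that:
\begin{itemize}[leftmargin=0.7cm]
\item away from finitely many vertices, $\Gamma$ is an embedded $C^1$ curve;
\item $\bar\chi$ is constant on the components of $\R^2\setminus\Gamma$ and differs on the two sides of each curve;
\item at each vertex $x_0$, every sequence $r_n\downarrow0$ has a subsequence along which $(\Gamma-x_0)/r_n$ converges in $C^1_\loc(\R^2\setminus\{0\})$, with multiplicity one, to $m$ distinct half-lines. We call $m$ the \emph{order} of $x_0$.
\end{itemize}
It is \emph{regular} if it is smooth up to the vertices and these are triple junctions with angles $2\pi/3$.

A \emph{strong solution with standard topology changes} is a family of networks $(\Gamma_t,\bar\chi(t))$ such that $\Hm\llcorner\Gamma_t$ and $\bar\chi(t)$ are continuous in $t$, and such that $\Gamma_t$ is a smooth curvature flow of regular networks outside a locally finite set of \emph{singular times}, among which we count $t=0$. At a singular time $T$, each vertex $x_0$ of $\Gamma_T$ must be of one of the following types.
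\begin{itemize}[leftmargin=0.9cm]
\item[(V)] The order of $x_0$ is two or three.
\item[(C)] \emph{Transversal edge collapse.} We have $T>0$, and there is a ball $B$ around $x_0$ such that, for $t<T$ close to $T$, the set $\Gamma_t\cap B$ consists of one edge of length $\ell(t)$, its two triple junctions, and four arcs from these to $\partial B$ that separate four different phases. As $t\uparrow T$, the edge shrinks to $x_0$, the curvature in $B$ stays bounded, and $\ell(t)\ge c(T-t)$ for some $c>0$.
\end{itemize}
\end{definition}

A strong solution is itself a multiphase Brakke flow satisfying the angle condition. Indeed, \eqref{eq:brakke} holds with equality between singular times and extends across them by continuity.

\subsection*{Notation}
We write $J$ for the counterclockwise rotation by $\pi/2$, $a\wedge b=Ja\cdot b$, $x^\perp$ for the normal component of $x$, and $\mu(\phi)=\int\phi\,d\mu$. The graph of $u$ over the half-line spanned by a unit vector $e$ is the curve $x\mapsto xe+u(x)Je$, and primes denote derivatives in $x$. The \emph{standard cross} $\mathbf C_\times$ is the union of the half-lines spanned by
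\[
e_j=(\cos\vartheta_j,\sin\vartheta_j),\qquad(\vartheta_1,\dots,\vartheta_4)=\big(\tfrac\pi3,\tfrac{2\pi}3,\tfrac{4\pi}3,\tfrac{5\pi}3\big).
\]
It results from the collapse of a horizontal edge whose right junction carries the arcs $1,4$ and whose left junction carries the arcs $2,3$. Flows \emph{converge} if the measures converge weakly at every time and the partitions converge in $L^1_\loc$, locally uniformly in time. A \emph{blow-up} at $(x_0,T)$ is a limit of the flows $\eps_n^{-1}(\mu_{T+\eps_n^2t}-x_0)$ for some $\eps_n\downarrow0$, where measures are dilated like length.

\section{Overview of the strategy}

We identify all blow-ups of a weak solution just after a singular time. This shows that the solution is smooth there, and that any two solutions are at distance $o(\sqrt{t-T})$. A maximum principle then shows that they coincide.

\subsection{Heuristics: Why the cross cannot persist}
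Write the four arcs near an edge collapse at time $0$ as graphs $u_j$ over $\mathbf C_\times$, and set $v=\sum_j(-1)^ju_j$. To leading order, $v$ solves the heat equation on the half-line. As long as no switch has happened, the four slopes agree at $x=0$, so $v'(0,t)=0$. Moreover $v(0,t)=\sqrt3\,\ell(t)$. Hence $v\approx b(x^2+2t)$, and transversality means $b<0$. For $t>0$ the edge would have negative length.

The difficulty is that a weak solution may have an arbitrarily complicated structure near the vertex, changing on a wild set of times. We will recover the boundary condition and the sign of $v(0,t)$ from integral identities that do not depend on this structure.

\subsection{Compactness and local regularity}
We use Huisken's monotonicity formula and three other standard properties of integral Brakke flows; see \cite{Brakke,Ilm94,Ton19}.
\begin{itemize}[leftmargin=1cm]
\item[(F1)] If $B_R(x)$ is disjoint from $\supp\mu_0$, then $B_{\sqrt{R^2-2t}}(x)$ is disjoint from $\supp\mu_t$.
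\item[(F2)] If $(x,t+s)$ lies in the space-time support and $s>0$, then $\mu_t(B_{2\sqrt s}(x))\ge c\sqrt s$.
\item[(F3)] One-sided limits in time exist, and $\mu_{t+}\le\mu_t\le\mu_{t-}$.
\end{itemize}
By Definition~\ref{def:weak}\,b), $\chi$ is locally constant outside the space-time support. The next three lemmas are derived from known results in Appendix~\ref{app}.

\begin{lemma}[Compactness]\label{lem:cpt}
A sequence of multiphase Brakke flows with locally bounded initial masses has a subsequence converging to a multiphase Brakke flow. The angle condition passes to the limit.
\end{lemma}

\begin{lemma}[Local regularity]\label{lem:reg}
Let $\mu^n\to\mu$. Suppose that, in an open subset $U$ of space-time, $\mu$ is a smooth flow of regular networks with multiplicity one. Then on compact subsets of $U$ the same is true of $\mu^n$ for large $n$, and the convergence is smooth.
\end{lemma}

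\begin{lemma}[Flat initial data]\label{lem:flat}
For $\eta>0$ and $k\in\mathbb N$ there is $\delta>0$ with the following property. Let a multiphase Brakke flow on $[0,T)$ be given initially, in $B_{2R}(x_0)$, by one $C^1$ graph of multiplicity one and slope at most $\delta$ that separates two different phases. Then for $0<t\le\min\{\delta R^2,T/2\}$ the flow is, in $B_R(x_0)$, a smooth graph $u$ of multiplicity one, and
\[
|u(\cdot,t)-u(\cdot,0)|\le\eta\sqrt t,\qquad|\partial_x^ju|\le\eta\,t^{(1-j)/2}\quad(1\le j\le k).
\]
\end{lemma}

\subsection{Flows out of cones}
An \emph{expander} is an integral varifold $\Sigma$ with $H=x^\perp/2$, so that $\sqrt t\,\Sigma$ is a Brakke flow. We call an expander asymptotic to $\mathbf C_\times$ \emph{switched} if it is a regular tree with two triple junctions, one carrying the ends $1,2$ and the other the ends $3,4$.

\begin{proposition}\label{prop:cone}
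Let $\mathbf C$ be a union of $m$ distinct half-lines starting at the origin, each separating two different phases. Let $(\mu,\chi)$ be a multiphase Brakke flow on $[0,\infty)$ with this initial datum.
\begin{itemize}[leftmargin=0.8cm]
\item[a)] If $m\in\{2,3\}$, then $\mu_t=\sqrt t\,\Sigma$, where $\Sigma$ is a smooth curve or a regular triod, of multiplicity one and uniquely determined by $\mathbf C$.
\item[b)] Let $\mathbf C=\mathbf C_\times$ with four different phases. Suppose that no limit of parabolic rescalings of $\mu$ about $(0,0)$ is the stationary cross. Then $\mu_t=\sqrt t\,\Sigma$, where $\Sigma$ is the unique switched expander.
\end{itemize}
\end{proposition}

\subsection{The quadruple junction splits}
The following is the central step.

\begin{proposition}\label{prop:split}
Let $(\mu,\chi)$ satisfy the angle condition, be defined beyond time $T$, and agree on $[0,T]$ with a strong solution that has a transversal edge collapse at $(x_0,T)$. Then no blow-up of $\mu$ at $(x_0,T)$ is a stationary cross for all $t\ge0$.
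\end{proposition}

\subsection{Smooth flows that are close at the parabolic scale}

\begin{proposition}\label{prop:close}
Let $\Gamma_t$ and $\tilde\Gamma_t$, $0<t<\delta$, be smooth flows of compact regular networks with bounded length. Suppose that for all sequences $t_n\downarrow0$ and $x_n\in\R^2$, along a subsequence, the flows
\[
t_n^{-1/2}(\Gamma_{t_nt}-x_n)\qquad\text{and}\qquad t_n^{-1/2}(\tilde\Gamma_{t_nt}-x_n)
\]
converge locally smoothly in $\R^2\times(0,\infty)$, with multiplicity one, to the same flow of regular networks (possibly empty). Then $\Gamma_t=\tilde\Gamma_t$ for all small $t$.
\end{proposition}

\section{Proof of the main theorems}

\textit{Step 1: Uniqueness for a short time.} Let $(\mu,\chi)$ and $(\tilde\mu,\tilde\chi)$ be multiphase Brakke flows that agree with a strong solution on $[0,T]$ and are defined beyond $T$. If $\Gamma_T$ has a vertex of type (C), assume that both satisfy the angle condition. We claim that they coincide and are smooth flows of regular networks on some interval $(T,T+\delta)$.

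Shift time so that $T=0$. Let $t_n\downarrow0$ and $x_n\in\R^2$, and rescale both flows about $(x_n,0)$ by $t_n^{-1/2}$. By Lemma~\ref{lem:cpt}, both converge along a subsequence, and the limits have the same initial datum.

If the rescaled distance from $x_n$ to the vertices of $\Gamma_0$ tends to infinity, this datum is empty or a line separating two phases. Otherwise we may assume that it is a translate of a tangent cone of $\Gamma_0$ at a vertex. In the empty case both limits are empty, by (F1). For a line or a vertex of type (V), Proposition~\ref{prop:cone}\,a) applies. At a vertex of type (C), each limit is a translate of a blow-up. By a diagonal argument, limits of rescalings of a blow-up are again blow-ups. So Proposition~\ref{prop:split} shows that Proposition~\ref{prop:cone}\,b) applies.

In all cases the two limits coincide and form a smooth flow of regular networks for $t>0$. By Lemma~\ref{lem:reg} the convergence is smooth. Since the sequences were arbitrary, $\mu$ and $\tilde\mu$ are smooth flows of regular networks for small $t>0$. They are compact by (F1) and have bounded length by \eqref{eq:brakke}. Proposition~\ref{prop:close} gives $\mu_t=\tilde\mu_t$ for small $t$.

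The expanders that occur are trees. Hence, for small $t$, every component of $\R^2\setminus\supp\mu_t$ contains points at distance greater than $\sqrt{2t}$ from $\Gamma_0$. By (F1) these points still have their initial phase, so $\chi(t)=\tilde\chi(t)$.

\textit{Step 2: Proof of Theorem~\ref{thm:main}\,i).} Let $T$ be the supremum of the times up to which $(\mu,\chi)$ agrees with the strong solution, and suppose $T<T_*$. Then $\chi(T)=\bar\chi(T)$ by continuity, and $\mu_T\le\Hm\llcorner\Gamma_T$ by (F3). The reverse inequality follows from $\mu_T\ge|\nabla\bar\chi_i(T)|$ for all $i$, because every curve of $\Gamma_T$ separates two different phases. Step~1, with the strong solution as the second flow, contradicts the choice of $T$.

\textit{Step 3: Proof of Theorem~\ref{thm:main}\,ii) and iii).} By Lemma~\ref{lem:cpt} and part i), every subsequence has a further subsequence converging to the strong solution. So the whole sequence converges. Lemma~\ref{lem:reg} gives locally smooth convergence away from the singular times. The mass of $\mu_0^n$ outside a large ball tends to zero. By (F2), the supports of $\mu^n_t$ therefore stay in a fixed ball when $t$ ranges over a compact subset of $(0,T_*)$ and $n$ is large. This proves ii). The angle condition was used only at vertices of type (C), which gives iii).

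\textit{Step 4: Proof of Theorem~\ref{thm:cont}.} Continue the strong solution after time $T$ by a Kim--Tonegawa solution, and apply Step~1. The continuation is smooth on $(T,T+\delta)$, and its blow-ups are given by Proposition~\ref{prop:cone}. This yields the stated description, and shows that each edge separates two different phases. Finally, $\mu_{T+}\le\Hm\llcorner\Gamma_T$ by (F3), while $\mu_{T+}\ge|\nabla\bar\chi_i(T)|$ for all $i$ by lower semicontinuity. So the measures are continuous at $T$. \qed

\section{Flows out of cones}

\subsection{Behavior far from the vertex}
Let $(\mu,\chi)$ be as in Proposition~\ref{prop:cone}. By (F1) and Lemma~\ref{lem:flat}, there is $R_0\ge2$, depending only on $\mathbf C$, such that outside $B_{R_0\sqrt t}$ the flow consists of $m$ smooth graphs over the half-lines. Enlarging $R_0$ if necessary, each graph $u$ is defined for $x\ge R_0\sqrt t$ and satisfies $|\partial_x^ju|\le t^{(1-j)/2}$ for $0\le j\le10$, as well as $u_t=u''/(1+u'^2)$.

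The function $b=\sqrt t\,e^{-x^2/4t}$ satisfies $b_t\ge b''\ge0$ for $x^2\ge2t$, so it is a supersolution of the linear equation $b_t=b''/(1+u'^2)$. The maximum principle and interpolation give
\begin{equation}\label{eq:decay}
|u|\le C\sqrt t\,e^{-x^2/4t},\qquad|u'|+\sqrt t\,|u''|\le Ce^{-x^2/5t},
\end{equation}
with $C$ depending only on $\mathbf C$.

\subsection{Forward monotonicity}
Let $\Phi=t^{-1/2}e^{|x|^2/4t}$, and let $\psi\ge0$ be a compactly supported smooth function of $x/\sqrt t$. Insert $\phi=\Phi\psi$ in \eqref{eq:brakke}, and use the first variation formula for the field $\Phi\psi\,x/2t$ and the perpendicularity of $H$. With $W=H-x^\perp/2t$, this gives
\begin{equation}\label{eq:forward}
\int\Phi\psi\,d\mu_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Phi\,\big(-\psi|W|^2+\nabla\psi\cdot W\big)\,d\mu_t\,dt.
\end{equation}
Take $\psi_R=\psi_0(|x|/\sqrt t-R)$, where $\psi_0$ is a smooth cutoff with $\psi_0=1$ on $(-\infty,0]$ and $\psi_0=0$ on $[1,\infty)$. Define
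\[
\mathcal E(t)=\lim_{R\to\infty}\int\Phi\psi_R\,d(\mu_t-\Hm\llcorner\mathbf C).
\]
On the graphs, the difference of the two integrands is quadratic in $(u,u')$. Since $\frac25>\frac14$, \eqref{eq:decay} shows that the limit exists, uniformly over all $t$ and all flows with initial datum $\mathbf C$. Hence $\mathcal E$ is bounded, and $\mathcal E(t)$ is continuous under convergence of such flows. It is also invariant under parabolic rescaling.

The term $\nabla\psi_R\cdot W$ is quadratic in $(u,u',u'')$ as well, because $\nabla\psi_R$ is radial and $W$ is normal. The integral over $\mathbf C$ does not depend on $t$. Letting $R\to\infty$ in \eqref{eq:forward}, we obtain
\begin{equation}\label{eq:mono}
\mathcal E(t_2)+\int_{t_1}^{t_2}\!\!\int\Phi|W|^2\,d\mu_t\,dt\le\mathcal E(t_1).
\end{equation}

Suppose that $\mathcal E$ is constant. Then $W=0$, and \eqref{eq:forward} for general $\psi$ shows that the measures $t^{-1/2}\mu_t$ are non-increasing in $t$. As $\mathcal E$ is constant, they are all equal. Thus \emph{if $\mathcal E$ is constant, then $\mu_t=\sqrt t\,\Sigma$ for an expander $\Sigma$}.

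\subsection{Expanders with at most four ends}

\begin{lemma}\label{lem:exp}
Let $\Sigma$ be an expander that consists, outside a ball, of $m\le4$ graphs of multiplicity one and height $O(e^{-x^2/4})$ over the half-lines of $\mathbf C$.
\begin{itemize}[leftmargin=0.8cm]
\item[a)] If $m=2$ or $m=3$, then $\Sigma$ is a smooth curve or a regular triod, respectively. It has multiplicity one and is determined by $\mathbf C$.
\item[b)] If $\mathbf C=\mathbf C_\times$, then $\Sigma$ is a pair of disjoint curves, or $\mathbf C_\times$ itself, or a switched expander. There is at most one switched expander.
\end{itemize}
\end{lemma}

\begin{proof}
The varifold $\Sigma$ is stationary for the complete metric $g=e^{|x|^2/2}|dx|^2$, whose Gauss curvature is $-e^{-|x|^2/2}<0$. By the structure theorem of Allard and Almgren \cite{AA}, $\Sigma$ is a finite union of geodesic edges with constant integer multiplicities. At each vertex at least three edges meet, and their weighted unit tangents sum to zero. The unbounded edges have multiplicity one.

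\textit{Step 1: Topology.} If there is no vertex, $\Sigma$ is a union of disjoint complete geodesics. Otherwise let $K$ be the $g$-convex hull of the vertices. It is a point, a segment or a convex geodesic polygon, and it contains all bounded edges.

Suppose that $K$ is not a point. Let $p$ be an extreme point of $K$, with interior angle $\alpha_p\in[0,\pi)$. Let $n_p$ be the number of unbounded edges at $p$, and let $\theta_p\ge3-n_p$ be the total multiplicity of the bounded ones. Projecting the balance condition onto the bisector of the angle gives $\theta_p\cos(\alpha_p/2)\le n_p$. So $n_p\ge1$, and $n_p=1$ forces $\alpha_p\ge2\pi/3$. In every case $\pi-\alpha_p\le\frac\pi2n_p$. If $K$ had interior points, the Gauss--Bonnet formula would give
\[
2\pi<\sum_p(\pi-\alpha_p)\le\frac\pi2\sum_pn_p\le2\pi,
\]
which is impossible.

Hence $K$ is a segment. Its endpoints have $\alpha_p=0$, so each carries two unbounded edges, and there is no further unbounded edge. Consequently there is no further vertex, and $K$ is an edge. Its multiplicity is the length of the sum of two distinct unit vectors, hence one. So $\Sigma$ is a regular tree with two triple junctions.

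If $K$ is a point, all edges at this point are unbounded. Then $\Sigma$ is a regular triod or, since four unit vectors with sum zero form two opposite pairs, a union of two crossing geodesics.

\textit{Step 2: Uniqueness.} The half-lines of $\mathbf C$ are $g$-geodesic rays. By the height bound, the $j$-th end of $\Sigma$ stays at bounded $g$-distance from the $j$-th half-line. In negative curvature, a complete geodesic is determined by its two points at infinity. This settles $m=2$, and shows that two crossing geodesics asymptotic to $\mathbf C_\times$ form $\mathbf C_\times$.

Let $b_j$ be the Busemann function of the $j$-th half-line. It is convex and of class $C^2$, and its Hessian is positive in every direction not parallel to $\nabla b_j$ \cite{HI}. The ray from $p$ asymptotic to the $j$-th half-line has initial tangent $-\nabla b_j(p)$. So the junction $p$ of a triod is a critical point, hence a minimizer, of $b_1+b_2+b_3$. If there were a second minimizer, each $b_j$ would be affine along the geodesic from $p$ to it. This is impossible, since $\nabla b_1(p)$ and $\nabla b_2(p)$ are not parallel.

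Likewise, consider a tree whose junctions $p,q$ carry the ends $i,j$ and $k,l$, respectively. The pair $(p,q)$ minimizes the convex function
\[
\Lambda(p,q)=b_i(p)+b_j(p)+d_g(p,q)+b_k(q)+b_l(q),
\]
and by the same argument it is the only minimizer. Since $\Sigma$ is embedded, the pairing is $\{1,2\},\{3,4\}$ or $\{1,4\},\{2,3\}$. For the second pairing and $\mathbf C=\mathbf C_\times$, the derivative of $\Lambda$ at $(0,0)$ in the direction $(y,z)$ is
\[
-(e_1+e_4)\cdot y-(e_2+e_3)\cdot z+|y-z|=|y-z|-(y-z)\cdot(1,0)\ge0.
\]
So $(0,0)$ is a minimizer, and no tree with this pairing exists.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cone}}
By \eqref{eq:mono}, $\mathcal E$ has finite limits $\mathcal E(0+)$ and $\mathcal E(\infty)$. By Lemma~\ref{lem:cpt}, we can take limits of the rescalings of $\mu$ along scales tending to $0$ and to $\infty$. These are flows with initial datum $\mathbf C$ on which $\mathcal E$ is constant, with values $\mathcal E(0+)$ and $\mathcal E(\infty)$. So they are generated by expanders, to which Lemma~\ref{lem:exp} applies by \eqref{eq:decay}.

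In case b) the cross is excluded by assumption. Two disjoint curves are excluded too, because they would leave two different phases in one component of the complement. Thus in both cases the two limits are generated by the same expander $\Sigma$. It follows that $\mathcal E(0+)=\mathcal E(\infty)$. Hence $\mu$ is itself self-similar and equals $\sqrt t\,\Sigma$. \qed

\section{Splitting of the quadruple junction}

Let $N(x)=\max_jx\cdot e_j$ and $D_r=\{N<r\}$. The set $D_r$ is a rhombus, and $N(x)=x\cdot e_j$ in the sector of half-angle $\pi/6$ around $e_j$.

\subsection{Time slices with small total curvature}
The next lemma is the only place where the angle condition is used.

\begin{lemma}\label{lem:core}
Let $\mu$ be a time slice with $H\in L^2_\loc(\mu)$ that has the property in Definition~\ref{def:angle}. Suppose that near $\partial D_r$ it consists of four $C^1$ graphs $u_j$ of multiplicity one over the half-lines of $\mathbf C_\times$, with $|u_j(r)|\le r/10$. Set
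\[
\kappa=\int_{D_r}|H|\,d\mu,\qquad\omega=\kappa+\max_j|u_j'(r)|.
\]
If $\omega\le1/10$, then, with a universal constant $C$,
\begin{align}
|\arctan u_i'(r)-\arctan u_j'(r)|&\le\kappa\quad\text{for all }i,j,\label{eq:core1}\\
\mu(D_r)&\ge4r,\label{eq:core2}\\
\sum_j(-1)^ju_j(r)&\ge-C\omega\big(r+\mu(D_r)\big).\label{eq:core3}
\end{align}
\end{lemma}

\begin{proof}
Let $X_j=re_j+u_j(r)Je_j$, and let $n_j$ be the outward unit tangent at $X_j$. The set $\supp\mu\cap\overline{D_r}$ has finitely many components. For each component $Z$ and each smooth vector field $Y$,
\begin{equation}\label{eq:firstvar}
\int_Z\tau\cdot(\nabla Y)\tau\,d\mu=-\int_ZH\cdot Y\,d\mu+\sum_{X_j\in Z}Y(X_j)\cdot n_j,
\end{equation}
where $\tau$ is a unit tangent. Constant fields $Y$ give $|\sum_{X_j\in Z}e_j|\le5\omega<1$. So $Z$ contains none of the $X_j$, two opposite ones, or all four. Two disjoint paths in the rhombus cannot join the two opposite pairs. Hence one component $Z$ contains all four points.

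Let $\theta$ denote the angle of a tangent to any of the arcs. By the angle condition, $e^{6i\theta}$ is a well-defined continuous function on $Z$. The vector $H$ agrees almost everywhere on each arc with the curvature of that arc, since overlapping $W^{2,2}$ arcs have the same curvature almost everywhere. The image of $Z$ under $e^{6i\theta}$ is therefore a connected subset of the circle of length at most $6\kappa$. Thus there is a continuous function $\hat\theta$ on $Z$ with
\[
\hat\theta\equiv\theta\pmod{\pi/3},\qquad\osc\hat\theta\le\kappa,\qquad\hat\theta(X_j)=\arctan u_j'(r),\qquad|\hat\theta|\le\omega.
\]
This proves \eqref{eq:core1}.

On each oriented arc let $\xi$ be the vector $\tau$ rotated by $-\hat\theta$. Its angle is a multiple of $\pi/3$, so $\xi$ is constant along the arc. For the outward orientation, $\xi=e_j$ at $X_j$. At any interior point of $Z$, the tangents of the outgoing arcs sum to zero, because the first variation has no atoms. The same then holds for the vectors $\xi$, which arise from these tangents by a common rotation. Integrate $\xi\cdot\tau=\partial_\tau(\xi\cdot x)$ along the arcs, using a partition of unity. All interior endpoint terms cancel, and
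\[
\mu(D_r)\ge\int_Z\xi\cdot\tau\,d\mu=\sum_je_j\cdot X_j=4r.
\]
This is \eqref{eq:core2}.

Finally, take $Y=Ax$ with $A=\operatorname{diag}(3,-1)$ in \eqref{eq:firstvar}. The function $\tau\cdot A\tau=4\cos^2\theta-1$ equals $3$ or $0$ at multiples of $\pi/3$. So it is at least $-4\omega$ on $Z$. Moreover $e_j\cdot Ae_j=0$ and $e_j\cdot AJe_j=(-1)^j\sqrt3$, whence
\[
AX_j\cdot n_j=(-1)^j\sqrt3\,u_j(r)+O(\omega r).
\]
The curvature term is $O(\kappa r)$, and \eqref{eq:core3} follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:split}}
Let $(x_0,T)=(0,0)$. Suppose that the rescalings $\mu^n$ at scales $\eps=\eps_n\downarrow0$ converge to a stationary cross for $t\ge0$.

\textit{Step 1: Graph representation.} For $t<0$ the curvature near the origin is bounded. So are the velocities of the two junctions, whose normal components are curvatures. Hence the four arcs converge in $C^1$ as $t\uparrow0$ to $C^{1,1}$ arcs starting at the origin. The total curvature of the short edge tends to zero. After a rotation, the limit arcs are therefore tangent to $e_1,\dots,e_4$, and the short edge is asymptotically horizontal.

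In a small fixed ball the arcs are graphs with bounded $u_j''$ and $\partial_tu_j$, and $u_j(0,0)=u_j'(0,0)=0$. For the rescaled graphs and junctions $p_\pm$, which we denote by the same letters, interpolation gives
\begin{equation}\label{eq:past}
\begin{aligned}
|u_j|&\le C\eps(x^2+|t|),&\qquad|u_j'|&\le C\eps\big(|x|+\sqrt{|t|}\big),\\
|u_j''|&\le C\eps,&|p_\pm|&\le C\eps|t|
\end{aligned}
\end{equation}
for $-c\eps^{-2}\le t\le0$ and $x\le2S$. Here $S=r_0/\eps$, and $r_0>0$ is small and fixed.

Thus $\mu^n$ converges to the stationary cross for all $t\in\R$. By Lemma~\ref{lem:reg}, the convergence is smooth on compact subsets of $(\R^2\setminus\{0\})\times\R$. For large $x$ we apply Lemma~\ref{lem:flat} and (F1) instead, choosing $r_0$ so that the slopes at $t=0$ are small enough. We conclude the following for every fixed $r>0$ and all large $n$. In $(D_S\setminus D_r)\times[0,2]$, the flow $\mu^n$ consists of four graphs $u_j$ of multiplicity one and slope at most $1/10$. On them $N=x$, and
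\begin{equation}\label{eq:graph}
|\partial_tu_j|+|u_j''|\le C|H|,\qquad|H\cdot e_j|\le|H|\,|u_j'|.
\end{equation}

\textit{Step 2: A time with small total curvature.} Apply \eqref{eq:brakke} on $[1,2]$ with a fixed cutoff that equals $1$ on $D_1$ and is supported in $D_2$. The two masses have the same limit, and $H\to0$ uniformly where the gradient of the cutoff does not vanish. So $\int_1^2\int_{D_1}|H|^2\,d\mu^n_t\,dt\to0$. For large $n$ there is thus a time $t_n\in[1,2]$ at which Lemma~\ref{lem:core} applies with $r=1$. In particular,
\begin{equation}\label{eq:good}
\mu^n_{t_n}(D_1)\ge4.
\end{equation}

\textit{Step 3: The dissipation is of order $\eps^2$.} Let $L\ge1$. Choose a smooth weight $\varrho$ on $[0,\infty)$ with $\varrho=1$ on $[0,2]$, $|\varrho'|\le\varrho/L$, and $\varrho$ equal to a multiple of $e^{-x/L}$ for $x\ge3$. Let $\zeta$ be a cutoff with $\zeta=1$ on $[0,S/2]$, $\zeta=0$ on $[3S/4,\infty)$, and $|\zeta'|\le1$. Put $\hat\phi=\varrho\zeta^2$ and $\phi=\hat\phi\circ N$. The function $\phi$ is smooth near the support of the flow, so it can be used in \eqref{eq:brakke}. Set
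\[
\mathcal D=\int_0^{t_n}\!\!\int\phi|H|^2\,d\mu^n_t\,dt.
\]
By \eqref{eq:past} and \eqref{eq:good},
\[
\mu^n_0(\phi)\le4\int_0^\infty\hat\phi\,dx+C_L\eps^2,\qquad\mu^n_{t_n}(\phi)\ge4\int_0^\infty\hat\phi\,dx.
\]
By \eqref{eq:graph}, on the $j$-th graph we have
\[
|\nabla\phi\cdot H|\le\tfrac12\phi|H|^2+\big(L^{-2}\hat\phi+4\varrho\,\zeta'^2\big)u_j'^2.
\]
The slopes are bounded, so the range $x\ge S/2-1$ contributes at most $C_Le^{-S/2L}\le C_L\eps^2$ to the integral of the last term. Hence \eqref{eq:brakke} gives
\begin{equation}\label{eq:diss}
\frac12\mathcal D\le C_L\eps^2+\frac C{L^2}\sum_j\int_0^{t_n}\!\!\int_2^{S/2-1}\varrho\,u_j'^2\,dx\,dt.
\end{equation}
On each unit interval, $\int u_j'^2\le C\int(u_j^2+u_j''^2)$, and $\varrho$ varies by a factor of at most $e$. Also,
\[
u_j(x,t)^2\le2u_j(x,0)^2+4\int_0^t(\partial_tu_j)^2.
\]
By \eqref{eq:past} and \eqref{eq:graph}, the sum in \eqref{eq:diss} is thus at most $C_L\eps^2+C\mathcal D$, with $C$ independent of $L$. Fixing $L$ large and absorbing, we obtain
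\begin{equation}\label{eq:D}
\mathcal D\le C\eps^2.
\end{equation}

\textit{Step 4: The linearized flow.} By \eqref{eq:past}, \eqref{eq:graph} and \eqref{eq:D}, the functions $u_j/\eps$ are bounded in $L^2_\loc((0,\infty)\times(-\infty,1))$. They solve $w_t=a_nw''$ with $a_n=(1+u_j'^2)^{-1}\to1$ locally smoothly. A subsequence therefore converges locally smoothly to solutions $w_j$ of the heat equation. These satisfy
\begin{gather}
|w_j|\le C(x^2+|t|),\qquad|w_j''|\le C\qquad\text{for }t\le0,\label{eq:wpast}\\
\int_0^1\!\!\int_0^\infty e^{-x/L}\big(w_j^2+w_j''^2+(\partial_tw_j)^2\big)\,dx\,dt<\infty.\label{eq:wfut}
\end{gather}
In particular, $w_j(\cdot,t)$ is $C^1$ up to $x=0$ for a.e.\ $t$. Put $v=\sum_j(-1)^jw_j$.

Let $t<0$. By the angle condition at the triple junctions, the four slopes there agree up to the total curvature of the short edge, which is $O(\eps^2)$. Together with \eqref{eq:past}, this gives $v'(0,t)=0$. At the junctions, the heights are $p_+\cdot Je_j$ for $j=1,4$ and $p_-\cdot Je_j$ for $j=2,3$. Their alternating sum is $\sqrt3\,(p_+-p_-)\cdot(1,0)$. The rescaled edge is almost horizontal and has length $\ell(\eps^2t)/\eps\ge c\eps|t|$. Hence
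\begin{equation}\label{eq:bcpast}
v'(0,t)=0,\qquad v(0,t)\ge c|t|\qquad\text{for }t<0.
\end{equation}

Now let $t\in(0,1)$. By \eqref{eq:D} and Fatou's lemma, the number
\[
h(t)=\liminf_{n\to\infty}\frac1\eps\Big(\int_{D_2}|H|^2\,d\mu_t^n\Big)^{1/2}
\]
is finite for a.e.\ $t$. Fix such a $t$ at which all $\mu^n_t$ have the property in Definition~\ref{def:angle}, and pass to a subsequence realizing the limit inferior. For fixed $r\in(0,1)$ we have $\mu^n_t(D_r)\to4r$. So Lemma~\ref{lem:core} applies for large $n$, with $\limsup\kappa/\eps\le2h(t)\sqrt r$. Dividing \eqref{eq:core1} and \eqref{eq:core3} by $\eps$ and passing to the limit gives
\[
|w_i'(r,t)-w_j'(r,t)|\le2h(t)\sqrt r,\qquad v(r,t)\ge-Cr\Big(h(t)\sqrt r+\max_j|w_j'(r,t)|\Big).
\]
Letting $r\downarrow0$, we find
\begin{equation}\label{eq:bcfut}
v'(0,t)=0,\qquad v(0,t)\ge0\qquad\text{for a.e. }t\in(0,1).
\end{equation}

\textit{Step 5: Conclusion.} By the Neumann conditions and \eqref{eq:wpast}--\eqref{eq:wfut}, the even extension of $v$ solves the heat equation on $\R\times(-\infty,1)$. For $t<0$, $v''$ is a bounded ancient solution, hence a constant $2b$. With \eqref{eq:wpast} this gives $v=b(x^2+2t)$ for $t<0$, and \eqref{eq:bcpast} gives $b<0$. Solutions of the heat equation are unique under the growth condition \eqref{eq:wfut}, so the same formula holds for $t\in(0,1)$. Then $v(0,t)=2bt<0$, which contradicts \eqref{eq:bcfut}. \qed

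\section{Uniqueness of smooth flows that are close at the parabolic scale}\label{sec:close}

We prove Proposition~\ref{prop:close}. The symbol $o(\cdot)$ refers to $t\downarrow0$ and is uniform in space.

\textit{Step 1: A common parametrization.} Arguing by contradiction from the hypothesis, we find $c>0$ such that the following holds for small $t$. All edges have length at least $4c\sqrt t$. For each junction $p$ of $\Gamma_t$, the ball $B_{2c\sqrt t}(p)$ meets $\Gamma_t$ only in a triod centered at $p$. After rescaling by $t^{-1/2}$, both networks are locally bounded in every $C^k$ and are $o(1)$-close to each other. Let $\tilde p$ be the junction of $\tilde\Gamma_t$ close to $p$.

Parametrize $\Gamma_t$ by $\gamma(\cdot,t)\colon G\to\R^2$ on a fixed graph $G$, with $|\gamma_t|\le C/\sqrt t$. Let $s$ be the arc length of $\gamma$, $\tau=\gamma_s$, $\nu=J\tau$, and let $k$ be the curvature. Let $\eta$ be a cutoff equal to $1$ near $0$ and supported in $[0,c)$. By the implicit function theorem, $\tilde\Gamma_t$ is parametrized by $\tilde\gamma=\gamma+X$, where
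\[
X=Z+h\nu,\qquad Z=\sum_p\eta\big(|\gamma-p|/\sqrt t\big)(\tilde p-p),
\]
and $h$ vanishes at the junctions. Put
\[
M(t)=\max_G|X|=o(\sqrt t),\qquad q=|\tilde\gamma_s|,\qquad\bar\gamma=\tfrac12(\gamma+\tilde\gamma).
\]
Let $\beta=o(1)$ be the angle from $\tau$ to the unit tangent $\tilde\tau$ of $\tilde\gamma$. Since both networks are regular, $\beta$ is continuous on $G$. The construction is scale invariant, and $q\cos\beta-1=X_s\cdot\tau=(Z\cdot\tau)_s-kX\cdot\nu$. Therefore
\begin{equation}\label{eq:bounds}
|\gamma_t|+|\tilde\gamma_t|+|\gamma_{ss}|+|\tilde\gamma_{ss}|\le\frac C{\sqrt t},\qquad|q-1|\le C\Big(\frac M{\sqrt t}+\beta^2\Big).
\end{equation}

\textit{Step 2: The area function.} Consider the one-form $X\wedge d\bar\gamma$ on $G$. If $\theta$ is the tangent angle of $\gamma$, the flow equation reads $\gamma_t\wedge d\gamma=-d\theta$, and likewise for $\tilde\gamma$. Hence
\[
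\partial_t(X\wedge d\bar\gamma)=d(X\wedge\bar\gamma_t)+\tilde\gamma_t\wedge d\tilde\gamma-\gamma_t\wedge d\gamma=d(X\wedge\bar\gamma_t-\beta).
\]
The function in the last bracket is continuous on $G$. So the integral of $X\wedge d\bar\gamma$ over any cycle is constant in time. It is also $O(M)$, hence zero. Consequently there is a continuous function $f$ on $G$, smooth on each edge, with
\begin{equation}\label{eq:f}
f_s=X\wedge\bar\gamma_s,\qquad f_t=X\wedge\bar\gamma_t-\beta,\qquad f_{ss}=X\wedge\bar\gamma_{ss}-q\sin\beta.
\end{equation}
Let $\Omega(t)$ be the sum of the oscillations of $f(\cdot,t)$ over the components of $G$. Then $\Omega\le CM=o(\sqrt t)$.

\textit{Step 3: Maximum principle.} We claim that $f_t\le CM^2/t$ at any point where $f(\cdot,t)$ attains its maximum over a component.

Suppose first that this point is a junction. Then $X\wedge\bar\gamma_s\le0$ for the three outgoing vectors $\bar\gamma_s$. These span the plane positively, so $X=0$. Hence $f_s=0$ and $f_{ss}\le0$ on each of the three edges. By \eqref{eq:f}, $\beta\ge0$ and $f_t=-\beta\le0$.

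At an interior point, $f_s=0$ and $f_{ss}\le0$. The inequality gives $\beta\ge-CM/\sqrt t$. If $\beta\ge C_1M/\sqrt t$ with $C_1$ large, then $f_t\le0$ by \eqref{eq:bounds} and \eqref{eq:f}. So we may assume $|\beta|\le CM/\sqrt t$, and then also $|q-1|\le CM/\sqrt t$. Since $X$ is parallel to $\bar\gamma_s$, we have $|X\wedge\tau|+|X\wedge\tilde\tau|\le CM|\beta|$. The vector $\gamma_t-\gamma_{ss}$ is parallel to $\tau$. The component of $\tilde\gamma_t-\tilde\gamma_{ss}$ normal to $\tilde\tau$ is $(1-q^2)\tilde k$, where $\tilde k$ is the curvature of $\tilde\gamma$. Therefore
\[
f_t\le f_t-f_{ss}=X\wedge(\bar\gamma_t-\bar\gamma_{ss})+q\sin\beta-\beta\le C\frac{M^2}t.
\]
This proves the claim. The same argument applies at minima. As $\Omega$ is locally Lipschitz, we obtain
\begin{equation}\label{eq:osc}
\frac{d\Omega}{dt}\le C\frac{M^2}t\qquad\text{for a.e.\ small }t.
\end{equation}

\textit{Step 4: Conclusion.} Let $M_1=\max|f_s|$. We have $f_s=-X\cdot\nu+o(1)M$. At a junction, $|\tilde p-p|$ is controlled by the three normal components of $X$, and everywhere $|X\cdot\tau|\le\max_p|\tilde p-p|$. Hence $M\le CM_1$ for small $t$.

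By \eqref{eq:bounds} and \eqref{eq:f}, $M_2:=\max|f_{ss}|=o(1)$. There is an arc of length $\min\{M_1/(2M_2),c\sqrt t\}$ on which $f_s$ has one sign and $|f_s|\ge M_1/2$. It follows that
\[
M^2\le CM_1^2\le C\,\Omega\max\{M_2,M_1/\sqrt t\}=o(1)\,\Omega.
\]
By \eqref{eq:osc}, the function $t^{-1/4}\Omega(t)$ is thus non-increasing for small $t$. It tends to zero as $t\downarrow0$. So $\Omega=0$, and then $M=0$. \qed

\appendix

\section{Auxiliary results on Brakke flows}\label{app}

\subsection{Proof of Lemma~\ref{lem:cpt}: Compactness}
Along a subsequence, the measures converge at every time to an integral Brakke flow \cite{Ilm94,Ton19}. At each time the partitions are bounded in $BV_\loc$. It remains to show that they are equicontinuous in time.

Consider the points $x\in B_R$ for which $\{x\}\times(t,t+h]$ meets the space-time support. By (F2) and Vitali's covering lemma, they form a set of area at most $C\sqrt h\,\mu_t(B_{R+2\sqrt h})$. At all other points the phase is constant on $(t,t+h]$. Since $\chi$ is continuous,
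\[
\|\chi(t+h)-\chi(t)\|_{L^1(B_R)}\le C\sqrt h\,\mu_t(B_{R+2\sqrt h}).
\]
The Arzel\`a--Ascoli theorem now applies, and $|\nabla\chi_i|\le\mu_t$ passes to the limit by lower semicontinuity.

The class of Brakke flows with the property in Definition~\ref{def:angle} is closed under weak convergence by \cite[Sections~2 and~6]{KT20}. We use this fact only for Theorem~\ref{thm:main}\,ii). \qed

\subsection{Proof of Lemma~\ref{lem:reg}: Local regularity}
Outside the support of $\mu$ we use (F2). Near an interior point of an edge we use Brakke's regularity theorem \cite{Brakke,KaT,Ton14}. It states that an integral Brakke flow which is $L^2$-close to a line, has mass below that of a double line at the initial time, and has a definite amount of mass at the final time, is a smooth graph in the interior, with estimates.

Near a junction we use \cite[Theorem~2.2]{TW}. Under the corresponding hypotheses with a straight regular triod in place of the line, it states the following for any fixed $\zeta<1$. In the interior, the flow consists of three graphs $f_j$ over intervals $x\ge l_j(t)$, which meet at angles $2\pi/3$ in a point $a(t)$. The parabolic $C^{1,\zeta}$ norms of the $f_j$ and the $C^{(1+\zeta)/2}$ norm of $a$ are controlled.

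After zooming in on the smooth limit, the hypotheses of both theorems follow from the convergence $\mu^n\to\mu$. Since the estimate of \cite{TW} is of class $C^{1,\zeta}$, we include the step to $C^{2,\alpha}$.

Take $\zeta=3/4$. Interior estimates give $|f_j''|+|\partial_tf_j|\le Cs^{\zeta-1}$ at distance $s$ from the junction. Fix a time, say $t=0$, and choose coordinates with $a(0)=0$ and $f_j'(0,0)=0$. Then $|f_j'|\le Cr^\zeta$, where $r=(s^2+|t|)^{1/2}$. Let $L_j(s,t)$ be the mollification of $l_j$ at time scale $s^2$, so that
\[
|\partial_sL_j|\le Cs^\zeta,\qquad|\partial_s^2L_j|+|\partial_tL_j|\le Cs^{\zeta-1}.
\]
The functions $g_j(s,t)=f_j(s+L_j(s,t),t)$ satisfy $|\partial_tg_j-\partial_s^2g_j|\le Cr^\zeta s^{\zeta-1}$ for $s>0$. Moreover $\partial_sg_j(0,t)$ does not depend on $j$. So the even extension $g$ of $g_i-g_j$ solves $g_t-g_{ss}=F$, where the $L^2$ average of $F$ over the parabolic cylinder of radius $r$ about the origin is at most $Cr^{1/2}$.

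Localize, represent $g$ by the heat kernel, and split the integral at $r=2\sqrt{|t|}$. Use the Cauchy--Schwarz inequality in the inner part, and a first-order Taylor expansion of the kernel in $t$ in the outer part. This gives
\[
|g(0,t)-g(0,0)-bt|\le C|t|^{5/4}\qquad\text{for some }|b|\le C.
\]
The values $g_j(0,t)$ are the three normal components of $a(t)$, and their differences determine $a(t)$. The base time was arbitrary, so $a$ is bounded in $C^{1,1/4}$. Each $f_j$ now solves a Dirichlet problem with H\"older coefficients whose boundary curve and boundary values are $C^{1,1/4}$ in time. Schauder estimates bound $f_j$ in the parabolic class $C^{2,1/2}$. From here the usual Schauder bootstrap for the triple junction system bounds all derivatives; see \cite{BR,Krummel}. These uniform bounds give smooth convergence. \qed

\subsection{Proof of Lemma~\ref{lem:flat}: Flat initial data}
First let the initial datum be a line separating two different phases. By (F1) for arbitrarily large discs, the support stays in the line. So the phases do not change, and $\mu_t$ is at least the length measure of the line. By Huisken's monotonicity formula its Gaussian integrals are at most $1$. Hence the flow is the stationary line.

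Now suppose that the lemma fails along a sequence $\delta_n\to0$, at points $(x_n,t_n)$. By (F1), we may assume that $x_n$ lies within distance $\sqrt{2t_n}$ of the initial graph. Rescale by $t_n^{-1/2}$ about $x_n$. By Lemma~\ref{lem:cpt}, a subsequence converges to a flow whose initial datum is a line, that is, to the stationary line. By Lemma~\ref{lem:reg} the convergence is smooth near $t=1$, a contradiction. \qed

\end{document}
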